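# Fermi's Golden Rule and Asymptotic Stability of the BPS Monopole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 't Hooft–Polyakov monopole of the $SU(2)$ Yang–Mills–Higgs equations in the Bogomolny–Prasad–Sommerfield (BPS) limit. Its Coulomb tail binds the massive gauge field and creates infinitely many metastable states. We prove that the monopole is asymptotically stable under all small finite energy perturbations that preserve the spherically symmetric 't Hooft–Polyakov ansatz, and that the Higgs field scatters to a free wave. No spectral hypothesis and no numerical computation is used. Fermi's golden rule is verified at all frequencies at once by an exact identity. The long range nonlinear terms are controlled by a first order auxiliary function, similar to one that An and Soffer used for scattering.

## 1. Introduction and Statement of Main Results

A magnetic monopole that has been disturbed keeps ringing for a very long time. We prove that, for small disturbances of the usual symmetric form, the ringing always dies out.

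### 1.1. Physical Motivation

Consider the $SU(2)$ Yang–Mills–Higgs equations on $\mathbb R^{1+3}$ without Higgs self-coupling. The ansatz of 't Hooft and Polyakov [17, 21],
$$A_0=0,\qquad A_i^a=\epsilon_{aij}\frac{x^j}{r^2}\big(1-w(t,r)\big),\qquad \Phi^a=\frac{x^a}{r}\phi(t,r),$$
reduces them to
$$w_{tt}-w_{rr}+\frac{w(w^2-1)}{r^2}+w\phi^2=0,\qquad \phi_{tt}-\phi_{rr}-\frac2r\phi_r+\frac{2w^2\phi}{r^2}=0. \tag{1.1}$$
The BPS monopole [3, 18] is the static solution
$$W=\frac r{\sinh r},\qquad H=\coth r-\frac1r .$$

In the simulations of Fodor and Rácz [7], an excited monopole retains part of the added energy and pulsates with amplitude close to $t^{-5/6}$. Forgács and Volkov [8] explained this at the linear level; see also [19]. The field $w$ has mass one and feels the attractive potential $H^2-1\approx-2/r$, which has infinitely many bound states. These states leak energy into the massless field $\phi$, but only while they overlap the core. Their lifetimes are therefore unbounded.

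### 1.2. Mathematical Motivation

Soffer and Weinstein [20] proved that a bound state of a Klein–Gordon equation decays when a coupling to the continuum does not vanish. This condition is Fermi's golden rule. An and Soffer [1] obtained two-sided bounds from the resulting ODE without normal forms. They also proved scattering for a source that is not known to lie in $L^1_tL^2_x$, by estimating the $L^2$ norm of a first order auxiliary function. Finitely many bound states are treated in [2].

For topological solitons, the model result is due to Kowalczyk, Martel and Muñoz [11].

**Theorem 1.1** ([11]). *Every sufficiently small odd $H^1\times L^2$ perturbation of the kink $\tanh(x/\sqrt2)$ of $\phi_{tt}-\phi_{xx}=\phi-\phi^3$ tends to zero in $H^1\times L^2$ on bounded intervals as $t\to\pm\infty$.*

Further results on kinks and internal modes are in [4, 5, 12], and the abelian Higgs vortex is treated under equivariant perturbations in [13]. These works involve finitely many modes and no Coulomb trapping. A linear $t^{-5/6}$ law for massive fields on black holes is proved in [16].

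For the Yang–Mills–Higgs equations, global existence goes back to [6], and orbital stability of monopoles is due to Stuart [14]. To our knowledge, no decay result was known for nonlinear perturbations of the monopole. We also know of no earlier proof that the linearization of (1.1) has no embedded eigenvalue.

### 1.3. Main Results

Write
$$w=W+u,\qquad \phi=H+\frac hr,\qquad U=(u,h),\qquad \langle r\rangle=1+r.$$
The energy space $\mathcal H$ consists of the pairs $(U,U_t)$ with $U|_{r=0}=0$ and
$$\|(U,U_t)\|_{\mathcal H}^2=\int_0^\infty\big(|U_t|^2+|U_r|^2+u^2\big)\,dr<\infty .$$

**Theorem 1.2** (Asymptotic stability). *There is $\varepsilon_0>0$ with the following property. If the data have norm $\varepsilon\le\varepsilon_0$ in $\mathcal H$, then the solution of (1.1) is global, its norm stays $O(\varepsilon)$, and*
$$\int_{\mathbb R}\int_0^\infty\frac{|U_t|^2+|U_r|^2+u^2}{\langle r\rangle^2}\,dr\,dt\lesssim\varepsilon^2. \tag{1.2}$$
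*Moreover, for every $R>0$,*
$$\lim_{t\to\pm\infty}\int_0^R\big(|U_t|^2+|U_r|^2+|U|^2\big)\,dr=0. \tag{1.3}$$

**Theorem 1.3** (Forward scattering of the Higgs field). *Under the same assumption, there is a radial finite energy solution $\phi_L$ of the free wave equation on $\mathbb R^{1+3}$ such that*
$$\|\nabla_{t,x}(\phi-H-\phi_L)(t)\|_{L^2(\mathbb R^3)}\to0\qquad\text{as } t\to+\infty.$$
*In addition, $A(t)-A_{BPS}\to0$ in $L^p(\mathbb R^3)$ for $2<p\le6$, and $\Phi(t)-\Phi_{BPS}\to0$ in $L^6(\mathbb R^3)$.*

Set $s=1/\sinh r$. The linearized operator is
$$L\begin{pmatrix}u\\h\end{pmatrix}=\begin{pmatrix}-u''+Vu+2Hs\,h\\-h''+2s^2h+4Hs\,u\end{pmatrix},\qquad V=\frac{3W^2-1}{r^2}+H^2=1+4s^2-\frac{2\coth r}{r}.$$
The next theorem says that every oscillation of the core is accompanied by a massless wave at infinity.

**Theorem 1.4** (Fermi's golden rule at all frequencies). *Let $\tau\in\mathbb R$. Suppose that $LU=\tau^2U$ on $(0,\infty)$, that $U(0)=0$, and that*
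$$\int_0^\infty n(U)\,dr<\infty,\qquad n(U):=\frac{|u|^2+|u'|^2}{\langle r\rangle^2}+|h'|^2 .$$
*Then $U=0$.*

**Remark 1.** Theorem 1.4 does not require $u$ to decay. Besides embedded eigenvalues, it excludes Coulomb threshold states with $\tau^2=1$, amplitude $r^{1/4}$ and no massless wave.

**Remark 2.** The data need no weights, no extra regularity and no orthogonality conditions. All the metastable states may be excited together.

### 1.4. On Soliton Resolution

Theorems 1.2 and 1.3 show that, near the monopole and within (1.1), the monopole is the only coherent structure that survives. In particular there are no small periodic or quasi-periodic pulsations of finite energy.

We do not prove the rate $t^{-5/6}$, and we do not construct a modified scattering state for $u$. Large perturbations, and perturbations outside the ansatz (including electrically charged ones), are not treated.

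### 1.5. Main Difficulties

- Question 1: How can one verify infinitely many golden rule conditions, uniformly up to the threshold?
- Question 2: How can one control the nonlinear force on the trapped waves far from the core?

#### 1.5.1. Question 1

The regular solution of $-e''+2s^2e=\tau^2e$ is $e_\tau=\coth r\sin\tau r-\tau\cos\tau r$. The golden rule amplitude of a mode $u$ is thus proportional to $\int e_\tau Hs\,u\,dr$. The modes are not explicit and the coupling is not small, so we do not try to compute these integrals.

Instead we apply the linearized Bogomolny operator. Conjugation by such a first order factor is a known device; see [12, 15]. For the conjugate system we find a quadratic expression that is monotone in $r$ for every $\tau$. It vanishes at both ends if there is no massless wave. This is done in Section 3.

#### 1.5.2. Question 2

Finite energy gives only $|\phi-H|\lesssim\varepsilon r^{-1/2}$, which exceeds the Coulomb potential for large $r$. Also, the source of the equation for $h$ is not expected to lie in $L^1_tL^2_r$.

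We pass to a first order auxiliary function, here $h_t+h_r$, and estimate it in $L^2$; the scattering proof in [1] has a similar step. The mass of $u$ bounds $\int u^2$ on every null line. Together these facts make the nonlinear force integrable (Section 4).

The Coulomb force has the wrong sign in the usual virial estimate. In Section 5 we therefore read the virial identity in both directions, and use finite differences to separate the trapped waves from the escaping ones.

## 2. Background

### 2.1. Setup

We use the identities
$$W=rs,\quad W'=-HW,\quad s'=-\Big(H+\frac1r\Big)s,\quad H'=\frac{1-W^2}{r^2}=1-H^2-\frac{2H}r. \tag{2.1}$$
We have $0<W<1$, and $H$ increases from $0$ to $1$ with $H(1)>0.3$. The function $V-2/r^2$ is smooth and even, and $V'=2/r^2+O(e^{-r})$ at infinity. In particular $V'\le C\langle r\rangle^{-2}$ on $(0,\infty)$.

System (1.1) becomes
$$\begin{aligned}u_{tt}-u_{rr}+(V+p)u&=-2Hs\,h+N_1,\\ h_{tt}-h_{rr}+2s^2h&=-4Hs\,u+N_2,\end{aligned} \tag{2.2}$$
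where
$$p=\frac{2Hh}r+\frac{h^2}{r^2},\qquad N_1=-\frac{Wh^2+(3W+u)u^2}{r^2},\qquad N_2=-\frac{2Hu^2}r-\frac{2(2W+u)uh}{r^2}.$$
If $f(0)=0$ and $\omega\ge0$ is nonincreasing, then
$$|f(r)|\le\sqrt r\,\|f'\|_{L^2},\qquad\int\omega\frac{f^2}{r^2}\le4\int\omega f'^2. \tag{2.3}$$

Local well-posedness in $\mathcal H$ is standard. The function $U/r^2$ solves a radial semilinear wave system on $\mathbb R^{1+5}$ with smooth coefficients. The Strichartz estimate from $\dot H^1\times L^2$ data and $L^1L^2$ sources to $L^4(\mathbb R^{1+5})$ (see [9]) controls $\|U/r\|_{L^4_{t,r}}$. This puts the terms of size $|U|^2/r^2$ in $L^2_{t,r}$. The other terms lie in $L^\infty_tL^2_r$ by (2.3).

Contraction then gives local existence, continuous dependence and persistence of regularity. Hence it suffices to prove a priori estimates when $U/r^2$ is smooth on $\mathbb R^5$ and compactly supported at each time. We assume this until (1.2) is proved.

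### 2.2. The Bogomolny Structure

Define
$$\alpha=u'+Hu+sh,\qquad\beta=h'-\frac hr+2su. \tag{2.4}$$
By (2.1),
$$LU=\Big(-\alpha'+H\alpha+s\beta,\ -\beta'-\frac\beta r+2s\alpha\Big), \tag{2.5}$$
and therefore
$$q(U):=\int\Big(\alpha^2+\frac{\beta^2}2\Big)dr=\int\Big(u'^2+Vu^2+4Hs\,uh+\frac{h'^2}2+s^2h^2\Big)dr .$$

**Lemma 2.1.** *If $(U,0)\in\mathcal H$, then $q(U)\approx\|(U,0)\|_{\mathcal H}^2$.*

*Proof.* Write $q=q_0+k$, where $k=\int\big((V-1-2r^{-2})u^2+4Hs\,uh\big)$. By (2.3), $q_0$ is equivalent to the squared norm. The form $k$ is sequentially weakly continuous.

Suppose $q_0(U_n)=1$ and $q(U_n)\to0$. A weak limit $U$ then has $k(U)=-1$ and $q(U)=0$. So $U\neq0$ and $\alpha=\beta=0$. The solutions of this first order system are spanned by
$$\big(rW',\ r(rH)'\big)\qquad\text{and}\qquad\big(rs\coth r,\ rs^2\big).$$
The second is unbounded at $0$. The first is regular at $0$ but has $h'\to1$ at infinity. Thus no nonzero combination has finite norm, a contradiction. ∎

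Put $\tilde\alpha=\alpha+uh/r=w_r+w\phi$ and $\tilde\beta=\beta+u^2/r=r\phi_r-(1-w^2)/r$. From (1.1),
$$\partial_te=\partial_rj,\qquad e=u_t^2+\tilde\alpha^2+\tfrac12(h_t^2+\tilde\beta^2),\qquad j=2u_t\tilde\alpha+h_t\tilde\beta. \tag{2.6}$$
Here $e$ is the usual energy density minus $\partial_r\big(\phi(1-w^2)\big)$.

**Lemma 2.2.** *For small $\varepsilon$ the solution is global, and*
$$\|(U,U_t)(t)\|_{\mathcal H}\lesssim\varepsilon,\qquad|u|\lesssim\varepsilon\min(1,\sqrt r),\qquad|h|\lesssim\varepsilon\sqrt r. \tag{2.7}$$
*On every segment $\ell\subset\{r\ge1\}$ of a line $t\pm r=\mathrm{const}$,*
$$\int_\ell u^2\,dr\lesssim\varepsilon^2. \tag{2.8}$$

*Proof.* The $L^2$ norms of $uh/r$ and $u^2/r$ are bounded by the square of the $\mathcal H$ norm. By Lemma 2.1, the conserved quantity $\int e\,dr$ is comparable to that square while it is small. A continuity argument gives (2.7).

Differentiate $\int_{r(t)}^\infty e\,dr$ along $\ell$, where $\dot r=\pm1$. By (2.6), $\int_\ell(e\pm j)\lesssim\varepsilon^2$. Now $e\pm j\ge(\tilde\alpha\pm u_t)^2$, and
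$$\tilde\alpha\pm u_t=\frac{du}{dr}+\phi u+sh,$$
where $d/dr$ is the derivative along $\ell$. Since $\|sh\|_{L^2(\ell)}\lesssim\varepsilon$, we get $\|du/dr+\phi u\|_{L^2(\ell)}\lesssim\varepsilon$. Multiply by $u$ and integrate. As $\phi\ge1/4$ on $\ell$ and $|u|\lesssim\varepsilon$, (2.8) follows. ∎

## 3. An ODE Identity for the Golden Rule

Let $LU=\tau^2U$. Applying the operators (2.4) to (2.5) gives
$$\alpha''=\Big(1-\frac{2H}r+2s^2-\tau^2\Big)\alpha-\frac{2s}r\beta,\qquad\beta''=\Big(\frac2{r^2}+2s^2-\tau^2\Big)\beta-\frac{4s}r\alpha. \tag{3.1}$$

**Proposition 3.1.** *For a real solution of (3.1), set*
$$J=W(\alpha\beta'-\alpha'\beta-H\alpha\beta),$$
$$K=(2r+r^2H)(\beta'^2+\tau^2\beta^2)+2W^2\beta\beta'-\Big(\frac4r+2H\Big)\beta^2 .$$
*Then*
$$\begin{aligned}(K-4J)'={}&4(\beta'+Ws\beta-2s\alpha)^2+(2rH-1+W^2)\beta'^2\\&+\big[2H'+\tau^2(2rH+3-3W^2)\big]\beta^2,\end{aligned} \tag{3.2}$$
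*and the coefficients of the last two terms are positive for $r>0$.*

*Proof.* By (3.1),
$$(\alpha\beta'-\alpha'\beta)'=\Big(\frac2{r^2}-1+\frac{2H}r\Big)\alpha\beta-\frac{4s}r\alpha^2+\frac{2s}r\beta^2 .$$
By (2.1), $H^2-H'+2r^{-2}-1+2H/r=2s^2$. Hence
$$J'=-4s^2\alpha^2+2s^2\beta^2-2WH\alpha\beta'+2Ws^2\alpha\beta .$$
Next, $(2r+r^2H)'=3+2rH-W^2$. The second equation of (3.1) gives
$$\begin{aligned}K'={}&(3+2rH+W^2)\beta'^2+8Ws\,\beta\beta'-(16s+8WH)\alpha\beta'-8Ws^2\alpha\beta\\&+\Big[\tau^2(3+2rH-3W^2)+4s^2+4W^2s^2+\frac4{r^2}-2H'\Big]\beta^2 .\end{aligned}$$
Subtracting $4J'$ and using $r^{-2}-s^2=H'$ yields (3.2).

The coefficient of $\beta^2$ is positive because $H'>0$ and $W<1$. For the other one,
$$(2rH-1+W^2)\sinh^2r=r\sinh2r+r^2-3\sinh^2r=\sum_{k\ge2}\Big(k-\frac32\Big)\frac{(2r)^{2k}}{(2k)!}>0.\qquad∎$$

*Proof of Theorem 1.4.* We may take $U$ real.

The radial function $U/r^2$ lies in $H^1_{loc}(\mathbb R^5)$. Away from the origin it solves an elliptic system whose coefficients are smooth on $\mathbb R^5$. A point has zero capacity, so the system holds across the origin and $U/r^2$ is smooth. Thus $\alpha,\beta=O(r)$ and $\alpha',\beta'=O(1)$ near $0$. It follows that $K-4J\to0$ as $r\to0$.

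The hypothesis and the equation show that $U$, $U'$ and $U''$ grow at most polynomially. Therefore $h''+\tau^2h=O(e^{-r/2})$.

Suppose $\tau\ne0$. Then $h=c_1\cos\tau r+c_2\sin\tau r+O(e^{-r/2})$, and this expansion may be differentiated twice. Since $h'\in L^2$, both constants vanish. So $\beta,\beta'=O(e^{-r/2})$, and $K-4J\to0$ at infinity. Integrating (3.2) gives $\beta=0$. Then $\alpha=0$ by (3.1), and $\tau^2U=0$ by (2.5).

Suppose $\tau=0$. Then $h'=O(e^{-r/2})$ and $h$ is bounded. For large $r$ we have $V\ge1/2$ and $-u''+Vu=O(e^{-r/2})$. Compare $\pm u$ with $Ce^{-r/2}+\delta e^{r/2}$ and let $\delta\to0$. This gives $u=O(e^{-r/2})$, and the same bound follows for $u'$. Pairing $LU=0$ with $(u,h/2)$ gives $q(U)=0$. Lemma 2.1 then gives $U=0$. ∎

We now make this uniform in $\tau$, by the compactness argument familiar from the limiting absorption principle.

**Proposition 3.2.** *Let $R_0\ge1$ and $\eta>0$. There is $R\ge R_0$ such that, for all $\tau\in\mathbb R$ and all $U\in H^1((0,R);\mathbb C^2)$ with $U(0)=0$,*
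$$\int_0^{R_0}|u|^2\,dr\le\eta\int_0^Rn(U)\,dr+R\int_0^Rr^2|(L-\tau^2)U|^2\,dr. \tag{3.3}$$

*Proof.* Otherwise, for each large integer $k$ there are $\tau_k$ and $U_k$ with
$$\int_0^{R_0}|u_k|^2=1,\qquad\int_0^kn(U_k)\le\frac1\eta,\qquad\int_0^kr^2|(L-\tau_k^2)U_k|^2\le\frac1k .$$
On each bounded interval, a subsequence converges uniformly, and weakly in $H^1$. The limit $U$ satisfies $U(0)=0$, $u\ne0$ and $\int_0^\infty n(U)\le1/\eta$.

Test the first component of $(L-\tau_k^2)U_k$ against some $\zeta\in C_c^\infty(0,\infty)$ with $\int u\zeta\neq0$. This shows that $\tau_k$ is bounded. Along a further subsequence $\tau_k\to\tau$, and $LU=\tau^2U$. This contradicts Theorem 1.4. ∎

## 4. Construction of the Auxiliary Function

Fix $T\ge2$ and let $I=[-T,T]$. In Sections 4 and 5, $\iint$ and $\|\cdot\|$ denote the integral and the $L^2$ norm over $I\times(0,\infty)$. A subscript restricts the range of $r$. No constant depends on $T$. Define
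$$X=\Big\|\frac u{\langle r\rangle}\Big\|,\qquad D_u=\Big\|\frac{u_r}{\langle r\rangle}\Big\|,\qquad D_h=\Big\|\frac{h_r}{\langle r\rangle}\Big\|,\qquad Y=\varepsilon+X+D_u+D_h,$$
and put $\kappa=|h_r|+|h|/r$. These norms are finite by (2.7). By (2.3),
$$\|u/r\|\lesssim Y,\qquad\|\kappa/\langle r\rangle\|\lesssim D_h. \tag{4.1}$$
Our goal is $Y\lesssim\varepsilon$.

Let $\chi$ be smooth, with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $\tilde h$ be the odd extension of $\chi h$ to $r\in\mathbb R$. The auxiliary function is
$$z=\tilde h_t+\tilde h_r,\qquad(\partial_t-\partial_r)z=S:=\tilde h_{tt}-\tilde h_{rr}. \tag{4.2}$$
The source $S$ is odd. By (2.2) and (2.7), for $r>0$,
$$|S|\lesssim\mathbf 1_{r\le1}|h_r|+e^{-r}(|u|+|h|)+\mathbf 1_{r\ge1}\frac{u^2}r. \tag{4.3}$$

**Lemma 4.1.** *The function $G(b)=|z(0,b)|+\int_I|S(t,b-t)|\,dt$ satisfies $\|G\|_{L^2(\mathbb R)}\lesssim Y$.*

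*Proof.* The curve $r=|b-t|$ consists of two null rays. Apply Cauchy–Schwarz along it, using (2.8) for the last term of (4.3). This gives
$$\Big(\int_I|S(t,b-t)|\,dt\Big)^2\lesssim\int_I\Big[\mathbf 1_{r\le1}h_r^2+e^{-r}(u^2+h^2)+\varepsilon^2\frac{u^2}{r^2}\Big]_{r=|b-t|}dt .$$
Integrate in $b$ and use (4.1). The initial value $z(0,\cdot)$ has $L^2$ norm $O(\varepsilon)$. ∎

**Proposition 4.2.** *Uniformly in $y\in\mathbb R$,*
$$\iint_{r\ge1,\ r+y\ge1}\kappa(t,r)^2\,u(t,r+y)^2\lesssim\varepsilon^2Y^2. \tag{4.4}$$

*Proof.* By (4.2), $|z(t,r)|\le G(t+r)$ for $t\in I$. Since $\tilde h_r$ is the even part of $z$, for $r>0$ we have
$$|\tilde h_r(t,r)|\le\tfrac12\big(G(t+r)+G(t-r)\big),\qquad\frac{|\tilde h(t,r)|}r\le\frac1{2r}\int_{t-r}^{t+r}G\le MG(t).$$
Here $M$ is the Hardy–Littlewood maximal operator. This use of $M$ for radial waves comes from Klainerman and Machedon [10].

For the terms $G(t\pm r)^2u(t,r+y)^2$, integrate first along $t\pm r=\mathrm{const}$ and use (2.8). For $MG(t)^2u(t,r+y)^2$, integrate first in $r$ and use (2.7). Each contribution is $O(\varepsilon^2\|G\|_{L^2}^2)$. ∎

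**Proposition 4.3.** *The nonlinear terms satisfy*
$$\|rp_ru\|+\|rN_1\|\lesssim\varepsilon Y,\qquad\iint\frac r{\langle r\rangle}|N_2|\,\kappa\lesssim\varepsilon Y^2. \tag{4.5}$$

*Proof.* We have $r|p_r|\lesssim\kappa(1+|h|/r)$. For $r\ge1$ this is $O(\kappa)$, and (4.4) applies. For $r\le1$, (2.7) gives $r|p_ru|\lesssim\varepsilon\kappa$.

Next, $r|N_1|\lesssim\varepsilon(|u|+e^{-r/2}|h|)/r$, and (4.1) applies.

Finally, $r|N_2|\lesssim\varepsilon|u|/r$ for $r\le1$, while $|N_2|\lesssim u^2/r+\varepsilon e^{-r}|u|$ for $r\ge1$. The only contribution not covered by (4.1) is
$$\iint_{r\ge1}\frac{u^2}r\kappa\le\|u/r\|\,\|u\kappa\|_{r\ge1}\lesssim\varepsilon Y^2.\qquad∎$$

## 5. Virial Argument

Suppose $v_{tt}-v_{rr}+Qv=g$. For the weights $a(r)$ below, which all vanish at $0$, integration by parts gives
$$\iint\Big(2a'v_r^2-\frac{a'''}2v^2-aQ_rv^2\Big)=\iint g\,(2av_r+a'v)-\Big[\int v_t(2av_r+a'v)\,dr\Big]_{-T}^T. \tag{5.1}$$
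In each application the last term is $O(\varepsilon^2)$, by (2.3) and (2.7). Implicit constants in this section do not depend on $R$.

### 5.1. Estimates for the derivatives

Take $a=r/(R+r)$ with $R\ge1$. If $v(0)=0$, then
$$\int\frac{v^2}{(R+r)^4}=\frac23\int\frac{vv_r}{(R+r)^3},\qquad\text{so}\qquad\int\frac{v^2}{(R+r)^4}\le\frac49\int\frac{v_r^2}{(R+r)^2}.$$
Consequently
$$\int\Big(2a'v_r^2-\frac{a'''}2v^2\Big)\ge\frac23\int\frac{R\,v_r^2}{(R+r)^2}.$$
We also have
$$|2av_r+a'v|\le\frac{2r}{R+r}\Big(|v_r|+\frac{|v|}r\Big).$$

Apply (5.1) to $u$, with $Q=V+p$. We use $aV'\le C\langle r\rangle^{-2}$, the bound $\iint|p_r|u^2\le\|rp_ru\|\,\|u/r\|$, and (4.5). The result is
$$\iint\frac{R\,u_r^2}{(R+r)^2}\lesssim\varepsilon^2+X^2+D_uD_h+\varepsilon Y^2. \tag{5.2}$$

Apply (5.1) to $h$, with $Q=2s^2$, and multiply by $R$. The term containing $Q_r$ has a favorable sign. Since $R|2ah_r+a'h|\le2r\kappa$ and $Hs$ decays exponentially, the linear source contributes $O(XD_h)$ uniformly in $R$. Hence
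$$\iint\frac{R^2h_r^2}{(R+r)^2}\lesssim XD_h+R(\varepsilon^2+\varepsilon Y^2). \tag{5.3}$$

Taking $R=1$ in (5.2) and (5.3), we find for small $\varepsilon$ that
$$Y\lesssim\varepsilon+X. \tag{5.4}$$
For general $R$, (5.2) gives $\iint_{r\le2R}u_r^2\lesssim RY^2$. Summing over dyadic shells, and using (5.3), we obtain
$$\|u_r/r\|_{r\ge R}\lesssim R^{-1/2}Y,\qquad\iint_{r\le R}h_r^2\lesssim Y^2+R(\varepsilon^2+\varepsilon Y^2). \tag{5.5}$$

### 5.2. Estimates for the escaping waves

Let $R\ge4$ and $0\le y\le1$. Write $\delta_yf(r)=f(r+y)-f(r)$. With $Q=V+p$, the function $v=\delta_yu$ solves
$$v_{tt}-v_{rr}+Qv=g:=\delta_y(-2Hs\,h+N_1)-u(t,r+y)\int_0^yQ_r(t,r+y')\,dy'.$$
For $r\ge1$ we have $r|Q_r|\lesssim r^{-1}+\kappa$. By (4.1), (4.4) and (4.5),
$$\|rg\|_{r\ge2}+\|rQ_rv\|_{r\ge2}\lesssim Y.$$
Since $v=\int_0^yu_r(t,r+y')\,dy'$, (5.5) gives
$$\|v/r\|_{r\ge R/2}+\|v_r/r\|_{r\ge R/2}\lesssim R^{-1/2}Y.$$

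Use (5.1) with $a=a_0(r/R)$. Here $a_0$ is smooth and nondecreasing, vanishes on $[0,\frac12]$, is constant on $[4,\infty)$, and has $a_0'\ge1$ on $[1,2]$. The last two bounds and Cauchy–Schwarz give
$$\frac1R\iint_{R\le r\le2R}(\delta_yu_r)^2\lesssim\varepsilon^2+R^{-1/2}Y^2 .$$
Now $u_r=\delta_1u-\int_0^1\delta_yu_r\,dy$. Therefore
$$\frac1R\iint_{R\le r\le2R}u_r^2\lesssim\varepsilon^2+R^{-1/2}Y^2+\iint_{r\le3R}u^2. \tag{5.6}$$

### 5.3. Estimates for the trapped waves

Take $R$ so large that $V'\ge r^{-2}$ for $r\ge R$. Apply (5.1) to $u$ with $a=a_1(r/R)$, where $a_1$ rises smoothly from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. This time we solve for the Coulomb term $\iint aV'u^2$.

The linear source contributes $O(e^{-R/2}Y^2)$. The terms containing $p_r$ and $N_1$ contribute $O(\varepsilon Y^2)$, by (4.5). The term $\iint a'u_r^2$ is bounded by (5.6). Thus
$$\iint_{r\ge2R}\frac{u^2}{r^2}\lesssim\varepsilon^2+(R^{-1/2}+\varepsilon)Y^2+\iint_{r\le3R}u^2 .$$
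The same right side therefore bounds $X^2$. Combine this with (5.4), fix $R$ large, and take $\varepsilon$ small. We obtain an absolute constant $R_0$ such that
$$Y^2\lesssim\varepsilon^2+\iint_{r\le R_0}u^2. \tag{5.7}$$

### 5.4. Conclusion of the argument

Let $\eta>0$, and let $R$ now be given by Proposition 3.2. Choose a smooth $\theta(t)\in[0,1]$, supported in $I$ and equal to $1$ on $[-T+1,T-1]$, with $|\theta'|+|\theta''|\lesssim1$. Then
$$(\partial_t^2+L)(\theta U)=F:=\theta\,(N_1-pu,\ N_2)+2\theta'U_t+\theta''U .$$
For $r\le R$, (2.7) gives $r|pu|+r|N_2|\le C_R\,\varepsilon|u|/r$. With (4.1) and (4.5), this yields
$$\|rF\|_{r\le R}\le C_R\,\varepsilon(1+Y).$$

Take the Fourier transform in $t$, apply (3.3) at each $\tau$, and integrate in $\tau$. Plancherel's theorem and (5.5) give
$$\iint_{r\le R_0}\theta^2u^2\le C\eta Y^2+C_\eta(\varepsilon^2+\varepsilon Y^2),$$
where $C$ is absolute. Removing $\theta$ costs $O(\varepsilon^2)$. Insert this in (5.7). Choosing first $\eta$ and then $\varepsilon_0$ small, we get
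$$Y\lesssim\varepsilon\qquad\text{uniformly in }T. \tag{5.8}$$

For the time derivatives, multiply (2.2) by $\langle r\rangle^{-2}U$ and integrate by parts. By (2.7), all terms without derivatives are bounded by $C\langle r\rangle^{-2}(u^2+|U|^2/r^2)$. So (2.3) gives $\|U_t/\langle r\rangle\|\lesssim Y$. Approximating the data in $\mathcal H$ and then letting $T\to\infty$ proves (1.2) for all small data.

It remains to prove (1.3). Consider
$$t\mapsto\int\frac e{\langle r\rangle^2}\,dr\qquad\text{and}\qquad t\mapsto\int\frac{|U|^2}{\langle r\rangle^4}\,dr .$$
Both functions are integrable, by (1.2) and (2.3). Both are Lipschitz, by (2.6), (2.7) and approximation. Hence both tend to zero as $t\to\pm\infty$.

On bounded intervals, it follows that $U_t,\tilde\alpha,\tilde\beta\to0$ in $L^2$. By (2.7), we also have $U\to0$ uniformly there. Then $uh/r$ and $u^2/r$ tend to zero in $L^2$ on bounded intervals, and so do $\alpha$ and $\beta$.

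Let $\zeta$ be a smooth compactly supported function equal to $1$ on a given interval $[0,R]$. By Lemma 2.1,
$$\|(\zeta U,0)\|_{\mathcal H}\lesssim\|\zeta\alpha+\zeta'u\|_{L^2}+\|\zeta\beta+\zeta'h\|_{L^2}\to0 .$$
This completes the proof of Theorem 1.2. ∎

## 6. Forward Scattering

We prove Theorem 1.3 with the auxiliary function of Section 4. For any solution in Theorem 1.2, Lemma 4.1, (5.8) and Fatou's lemma show that
$$b\mapsto\int_0^\infty|S(t,b-t)|\,dt\quad\text{belongs to }L^2(\mathbb R).$$
By (4.2) and dominated convergence, $z(t,b-t)$ converges in $L^2(db)$ as $t\to+\infty$. Its limit is the scattering state
$$z_+(b)=z(0,b)+\int_0^\infty S(t,b-t)\,dt .$$
Define
$$h_L(t,r)=\frac12\int_{t-r}^{t+r}z_+(b)\,db,\qquad\phi_L=\frac{h_L}r .$$
Then $\phi_L$ is a radial finite energy free wave, and $(\partial_t+\partial_r)h_L=z_+(t+r)$.

The odd and even parts of $z(t,r)-z_+(t+r)$ are $\partial_t(\tilde h-h_L)$ and $\partial_r(\tilde h-h_L)$. Both therefore tend to zero in $L^2$. By (1.3), we may replace $\tilde h$ by $h$ on $(0,\infty)$. For $f(0)=0$ and $f'\in L^2$ we have $\int r^2|(f/r)'|^2\,dr=\int|f'|^2\,dr$. This proves the first assertion.

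Next we claim that
$$\sup_{r>0}r^{-1/2}|U(t,r)|\to0 .$$
For $u$, this follows from (1.3), (2.3) and $|u|\lesssim\varepsilon$. For $h-h_L$, it follows from (2.3). For $h_L$, it is clear when $z_+$ has compact support. The general case follows by density, because $r^{-1/2}|h_L|\le\|z_+\|_{L^2}$.

Consequently,
$$\int\Big|\frac Ur\Big|^6r^2\,dr\le\sup_{r>0}\frac{|U|^4}{r^2}\int\frac{|U|^2}{r^2}\,dr\to0 .$$
Now $|A-A_{BPS}|$ and $|\Phi-\Phi_{BPS}|$ are constant multiples of $|u|/r$ and $|h|/r$. Both therefore tend to zero in $L^6(\mathbb R^3)$. The first is bounded in $L^2(\mathbb R^3)$ by (2.7), and interpolation gives the range $2<p\le6$. ∎
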